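\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ui}{\mathrm{i}}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newtheorem{cor}[teor]{Corollary}
\theoremstyle{remark}
\newtheorem*{oss}{Remark}

\title[Connected sums of K\"ahler manifolds]{Connected sum decompositions of compact K\"ahler manifolds and a topological Lefschetz theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study connected sum decompositions of compact K\"ahler manifolds of complex dimension at least three, with no assumption on the fundamental group. We show that the K\"ahler class has positive volume on exactly one summand and that the other summand is simply connected, so that no homology sphere with non-trivial fundamental group can split off. The same method gives a Lefschetz theorem for arbitrary smooth representatives of a K\"ahler class, which holds from dimension four on and fails in dimension three.
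\end{abstract}

\section{Introduction}

By the work of Johnson and Rees \cite{JR} and of Gromov \cite{G1}, the fundamental group of a compact K\"ahler manifold is never a non-trivial free product. Such a manifold therefore cannot be the connected sum of two non-simply connected manifolds.

This paper deals with the decompositions which that theorem does not see, where one summand is simply connected. The problem is to decide which summand may carry the fundamental group.

Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq 2$. Suppose that $M$ is homotopy equivalent to the connected sum of two closed connected smooth manifolds $M_1,M_2$, oriented so that the equivalence has degree one. Then
\[
H^2(M;\R)=H^2(M_1;\R)\oplus H^2(M_2;\R)\,,\qquad [\omega]=c_1+c_2\,,
\]
and the \emph{volumes} of the two summands,
\[
v_i=\int_{M_i}c_i^n\,,
\]
add up to $\int_M\omega^n>0$. For the blow-up of a point, $M_2=\overline{\C\mathbb P^n}$ and $v_2<0$. For a threefold with $b_3>0$ that is simply connected, one can split off $M_2=S^3\times S^3$ \cite{W}, and then $v_2=0$. In both cases the summand of non-positive volume is simply connected, and one may ask whether this always happens.

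The test case is a sum $X\#\Sigma$, where $X$ is simply connected and $\Sigma$ is a homology sphere. It has the cohomology ring of $X$. According to Kervaire \cite{Ke}, in dimension at least five $\pi_1(\Sigma)$ can be any finitely presented group with $H_1=H_2=0$. This includes groups with no non-trivial finite quotient \cite{Hi}, for which $X\#\Sigma$ has no finite covering to examine either.

\medskip
The question is well known in real dimension four. Kotschick, Morgan and Taubes \cite{KMT} proved that, when a closed symplectic $4$-manifold with $b^+>1$ is a connected sum, one summand is negative definite and its fundamental group has no non-trivial finite quotient. They pass to a finite covering in which the other summand is repeated, and apply Seiberg--Witten theory. Gompf's conjecture on the irreducibility of minimal symplectic $4$-manifolds predicts that this group is trivial, see \cite{Ko}. For K\"ahler manifolds of higher dimension we know of no earlier answer.

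\medskip
We settle the question in all these dimensions. Our argument does not apply to complex surfaces.

\begin{teor}\label{main}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n\geq 3$ which is homotopy equivalent to $M_1\#M_2$. Then exactly one of the volumes is positive, say $v_1>0$, and $M_2$ is simply connected. Moreover $v_2<0$, unless $b_2(M_2)=0$.

In particular, every summand with $b_2=0$ is simply connected, and every homology sphere summand is a homotopy sphere.
\end{teor}

In a connected sum the K\"ahler class is the sum of two forms with disjoint supports. From dimension four on, this is all that is needed.

\begin{teor}\label{lef}
Let $(M,\omega)$ be a compact connected K\"ahler manifold of complex dimension $n$. Let $U\subseteq M$ be open, and let $a$ be a closed $2$-form with compact support in $U$ such that $[a]=[\omega]$. Assume that either $n\geq 4$, or $n=3$ and the map $H^2_c(U;\R)\to H^2(U;\R)$ is onto. Then exactly one connected component $U_1$ of $U$ satisfies
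\[
\int_{U_1}a\wedge\omega^{n-1}>0\,,
\]
and $\pi_1(U_1)\to\pi_1(M)$ is surjective.
\end{teor}

For a tubular neighbourhood of an ample divisor this is part of the Lefschetz hyperplane theorem. Its extensions by Nori \cite{No} and by Napier and Ramachandran \cite{NR} use holomorphic positivity near the submanifold. In Theorem \ref{lef}, on the other hand, the support of $a$ need have no relation to the complex structure.

This matters in symplectic geometry. A \emph{symplectic hyperplane section} of a closed symplectic manifold $(M,\Omega)$ is a closed symplectic submanifold of real codimension two that is Poincar\'e dual to a positive multiple of $[\Omega]$. Those constructed by Donaldson \cite{Do} satisfy the Lefschetz theorem, but a general one need not. Giroux \cite{Gi} describes disconnected examples in $T^4$, due to Auroux, and shows that there are none in the standard tori of higher dimension. Similarly, a compact symplectic manifold $W$ has \emph{convex boundary} if its symplectic form has a primitive $\lambda$ near $\partial W$ with $\lambda\wedge(d\lambda)^{n-1}>0$ on $\partial W$. Such a boundary can be disconnected in every dimension \cite{Mc,MNW}.

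\begin{cor}\label{symp}
Let $M$ be a compact connected K\"ahler manifold of complex dimension $n\geq 4$, and let $\Omega$ be a symplectic form cohomologous to a K\"ahler form.
\begin{enumerate}
\item[(i)] Every symplectic hyperplane section $D$ of $(M,\Omega)$ is connected, and $\pi_1(D)\to\pi_1(M)$ is surjective.
\item[(ii)] If $W\subset M$ is a compact connected domain with non-empty convex boundary, then $\partial W$ and $M\setminus W$ are connected, and $\pi_1(M\setminus W)\to\pi_1(M)$ is surjective.
\end{enumerate}
\end{cor}

The extra hypothesis in dimension three cannot be dropped from Theorem \ref{lef}.

\begin{teor}\label{example}
There exist a smooth projective threefold $M$, a connected double covering of $M$, and a closed oriented smooth submanifold $D\subset M$ of real codimension two, such that $D$ is Poincar\'e dual to a K\"ahler class and the covering is trivial over $D$. Hence no component of $D$ surjects onto $\pi_1(M)$.
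\end{teor}

The proofs combine two known ideas. The first is $L^2$ Hodge theory on an infinite covering, as in \cite{G1,G2}. The second is that equations involving only the cup product are preserved by the circle action which defines the Hodge decomposition; this underlies Deligne's lemma in the work of Voisin \cite{V1,V2}. In section \ref{pre} we introduce compactly supported pieces of the K\"ahler class on a covering, and in section \ref{type} we prove that their harmonic parts have type $(1,1)$. Section \ref{vol} derives from this an estimate for their volume. Theorem \ref{main} is proved in section \ref{proofmain}, Theorem \ref{lef} and Corollary \ref{symp} in section \ref{prooflef}, and Theorem \ref{example} in section \ref{proofex}.

\section{Preliminaries}\label{pre}

Unless otherwise stated, forms are smooth and real, and cohomology has real coefficients. We omit the symbol $\wedge$ in long products.

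Let $p\colon N\to M$ be a connected covering, not necessarily regular. We give $N$ the pulled-back K\"ahler structure and write $\omega$ for $p^*\omega$. The metric is complete, and $N$ is either compact or of infinite volume. Denote by $\HH$ the space of square-integrable $2$-forms $h$ on $N$ with $\Delta h=0$. We need the following standard facts, see \cite[Section 1]{G2} or \cite[Chapters VI and VIII]{De}.

\begin{enumerate}
\item[(a)] A square-integrable harmonic form on $N$ is closed. Every closed square-integrable $2$-form $z$ can be written as
\[
z=z_0+\lim_{j\to\infty} d\gamma_j\,,
\]
where $z_0\in\HH$, the forms $\gamma_j$ have compact support, and the limit is in $L^2$. We call $z_0$ the \emph{harmonic part} of $z$.

\item[(b)] The Laplacian preserves bidegree and commutes with the contraction $\Lambda$ by $\omega$.

\item[(c)] Every element of $\HH$ is bounded. Indeed, for a fixed small $r>0$ each ball of radius $r$ in $N$ is isometric to a ball in $M$, so the interior elliptic estimates hold with uniform constants.

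\item[(d)] If $x$ is a real $2$-form of type $(2,0)+(0,2)$ and $t$ is a real primitive $(1,1)$-form, then
\begin{equation}\label{HR}
x^2\omega^{n-2}=(n-2)!\,|x|^2\,dV\,,\qquad t^2\omega^{n-2}=-(n-2)!\,|t|^2\,dV\,.
\end{equation}
\end{enumerate}

By (c), a product of elements of $\HH$ and powers of $\omega$ is square-integrable if it has at least one factor in $\HH$, and integrable if it has at least two.

\begin{lem}\label{subst}
Let $z$ be a closed $2$-form with compact support in $N$ and harmonic part $z_0$. For every closed square-integrable $(2n-2)$-form $u$,
\[
\int_N z\wedge u=\int_N z_0\wedge u\,.
\]
\end{lem}
\begin{proof}
By Stokes' theorem $\int_N d\gamma_j\wedge u=0$. The Cauchy--Schwarz inequality allows us to pass to the limit.
\end{proof}

We say that a closed $2$-form $a$ on $N$ is a \emph{piece} of the K\"ahler class if it has compact support and $\omega-a$ is exact on some open neighbourhood $U$ of $\supp a$. Its \emph{volume} is
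\[
v(a)=\int_N a\wedge\omega^{n-1}\,.
\]

\begin{lem}\label{idem}
Let $a$ be a piece with harmonic part $h$. Then
\begin{equation}\label{volume}
v(a)=\int_N a^n=\int_N a^2\omega^{n-2}=\int_N h^2\omega^{n-2}\,,
\end{equation}
and for every closed square-integrable $(2n-4)$-form $u$ we have
\begin{equation}\label{idempotent}
\int_N h^2u=\int_N h\,\omega\,u\,.
\end{equation}
\end{lem}
\begin{proof}
Write $\omega-a=d\lambda$ on $U$. If $u$ is any closed $(2n-4)$-form, then $\lambda\,a\,u$ has compact support in $U$, and so
\begin{equation}\label{idema}
\int_N a^2u=\int_N a\,\omega\,u\,.
\end{equation}
The choices $u=a^k\omega^{n-2-k}$, $0\leq k\leq n-2$, give the first two equalities in \eqref{volume}. The third follows from Lemma \ref{subst}, applied twice.

If $u$ is also square-integrable, then so are the closed forms $hu$, $au$ and $\omega u$. Lemma \ref{subst} and \eqref{idema} then yield
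\[
\int_N h^2u=\int_N a\,h\,u=\int_N a^2u=\int_N a\,\omega\,u=\int_N h\,\omega\,u\,.\qedhere
\]
\end{proof}

\section{Type of the harmonic part}\label{type}

Let $\delta$ be the operator which multiplies a form of type $(p,q)$ by $\ui(p-q)$. It is a real derivation of degree zero of the exterior algebra. It annihilates $\omega$ and every form of top degree, and by (b) it maps $\HH$ to itself. For a real $2$-form $h$,
\[
\delta h=2\ui\,(h^{2,0}-h^{0,2})\,,
\]
which vanishes precisely when $h$ has type $(1,1)$. We first differentiate equation \eqref{idempotent} by means of $\delta$.

\begin{lem}\label{half}
Assume $n\geq 3$. Let $a$ be a piece with harmonic part $h$, and set $x=\delta h$. Then
\begin{equation}\label{eqhalf}
2\int_N h\,x\,z\,\omega^{n-3}=\int_N x\,z\,\omega^{n-2}
\end{equation}
whenever $z\in\HH$, and whenever $z$ is a closed $2$-form with compact support.
\end{lem}
\begin{proof}
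Take $z\in\HH$. Applying $\delta$ to the top-degree forms $h^2z\,\omega^{n-3}$ and $hz\,\omega^{n-2}$ gives the pointwise identities
\[
2\,h\,x\,z\,\omega^{n-3}=-h^2(\delta z)\,\omega^{n-3}\,,\qquad x\,z\,\omega^{n-2}=-h\,(\delta z)\,\omega^{n-2}\,.
\]
Since $\delta z\in\HH$, we may use \eqref{idempotent} with $u=(\delta z)\,\omega^{n-3}$. It says that the two right-hand sides have the same integral, which is \eqref{eqhalf}.

If $z$ is closed with compact support, then by Lemma \ref{subst} neither side of \eqref{eqhalf} changes when $z$ is replaced by its harmonic part.
\end{proof}

Thus multiplication by $h$ acts on $x$ as half of multiplication by $\omega$. The next result shows that this is impossible for $x\neq0$ in two situations.

\begin{prop}\label{11}
Let $a$ be a piece, and let $U\supseteq\supp a$ be an open set on which $\omega-a$ is exact. Assume one of the following:
\begin{enumerate}
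\item[(A)] $n\geq 4$;
\item[(B)] $n\geq 3$, and the restriction to $U$ of every class in $H^2(N)$ has a representative with compact support in $U$.
\end{enumerate}
Then the harmonic part $h$ of $a$ has type $(1,1)$.
\end{prop}
\begin{proof}
Set
\[
x=\delta h\,,\qquad y=\delta x\,,\qquad \mathcal E=\int_N x^2\omega^{n-2}\,.
\]
By \eqref{HR} it is enough to prove that $\mathcal E=0$. The choice $z=x$ in \eqref{eqhalf} gives
\begin{equation}\label{E2}
\int_N h\,x^2\omega^{n-3}=\frac{\mathcal E}{2}\,.
\end{equation}

\smallskip
\noindent\emph{Case} (A). Applying $\delta$ to $h^3x\,\omega^{n-4}$ and to $hx\,\omega^{n-2}$ we find
\[
3\,h^2x^2\omega^{n-4}=-h^3y\,\omega^{n-4}\,,\qquad x^2\omega^{n-2}=-h\,y\,\omega^{n-2}\,.
\]
Now \eqref{idempotent}, first with $u=hy\,\omega^{n-4}$ and then with $u=y\,\omega^{n-3}$, shows that
\[
\int_N h^3y\,\omega^{n-4}=\int_N h^2y\,\omega^{n-3}=\int_N h\,y\,\omega^{n-2}=-\mathcal E\,.
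\]
Therefore
\[
\int_N h^2x^2\omega^{n-4}=\frac{\mathcal E}{3}\,.
\]
On the other hand, by \eqref{idempotent} with $u=x^2\omega^{n-4}$, this integral equals the one in \eqref{E2}. Hence $\mathcal E/3=\mathcal E/2$, and $\mathcal E=0$.

\smallskip
\noindent\emph{Case} (B). The form $x$ is closed, so there is a closed $2$-form $z$ with compact support in $U$ such that $x-z$ is exact on $U$. Put
\[
I=\int_N a\,x\,z\,\omega^{n-3}\,.
\]
As $a$ has compact support in $U$, Stokes' theorem, Lemma \ref{subst} and \eqref{E2} imply
\[
I=\int_N a\,x^2\omega^{n-3}=\int_N h\,x^2\omega^{n-3}=\frac{\mathcal E}{2}\,.
\]
As $z$ has compact support in $U$, where $\omega-a$ is exact, we also have
\[
I=\int_N x\,z\,\omega^{n-2}\,.
\]
By \eqref{eqhalf} and Lemma \ref{subst}, the last integral equals
\[
2\int_N h\,x\,z\,\omega^{n-3}=2I\,.
\]
Thus $I=0$, and again $\mathcal E=0$.
\end{proof}

\section{Estimate for the volume}\label{vol}

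On a compact covering the next statement is the Hodge index theorem. On a non-compact one the single positive direction disappears, because $\omega$ is not square-integrable.

\begin{prop}\label{index}
Let $a,b$ be pieces on $N$ whose harmonic parts have type $(1,1)$.
\begin{enumerate}
\item[(i)] If $v(a)>0$, then $N$ is compact.
\item[(ii)] If $v(a)>0$ and the supports of $a$ and $b$ are disjoint, then either $v(b)<0$ or $[b]=0$ in $H^2(N)$. In particular $v(b)\leq 0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $N$ is not compact, and let $h$ be the harmonic part of $a$. By (b), $\Lambda h$ is a square-integrable harmonic function. It is constant by (a), and it vanishes since $N$ has infinite volume. So $h$ is a primitive $(1,1)$-form, and \eqref{volume} and \eqref{HR} give
\[
v(a)=-(n-2)!\int_N|h|^2\,dV\leq 0\,.
\]
This proves (i).

In (ii) the manifold $N$ is compact by (i), and $[a],[b]\in H^{1,1}(N;\R)$. On this space the quadratic form
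\[
Q(\xi)=\int_N\xi^2\omega^{n-2}
\]
is non-degenerate, with exactly one positive direction. By \eqref{volume} we have $Q([a])=v(a)>0$, so $Q$ is negative definite on the orthogonal complement of $[a]$. That complement contains $[b]$, because $a\wedge b=0$. Since $Q([b])=v(b)$, the claim follows.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}

Set $M'=M_1\#M_2$ and let $f\colon M\to M'$ be a smooth homotopy equivalence, of degree one. The connecting sphere separates $M'$ into two open sets $V_1,V_2$, where $V_i$ is the complement of a closed ball in $M_i$. Because $H^2(S^{2n-1})=0$, every class in $H^2(V_i)$ has a representative with compact support in $V_i$.

Represent $c_i$ by a closed form $\alpha_i$ with compact support in $V_i$, extend it by zero to $M'$, and put
\[
U_i=f^{-1}(V_i)\,,\qquad a_i=f^*\alpha_i\,.
\]
The form $a_i$ has compact support in $U_i$, and $\omega-a_1-a_2$ is exact on $M$. Hence $\omega-a_i$ is exact on $U_i$, which means that $a_i$ is a piece. By \eqref{volume} its volume is $v_i$. Since $v_1+v_2>0$, we may number the summands so that $v_1>0$.

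\medskip
\noindent\emph{The summand $M_2$ is simply connected.} Let $G=\pi_1(M_2)$, and let $N'\to M'$ be the regular covering associated with the projection
\[
\pi_1(M')=\pi_1(M_1)*G\to G\,.
\]
It is trivial over $V_1$, so the preimage of $V_1$ is a disjoint union of copies $V^g$, indexed by $g\in G$. Let $p\colon N\to M$ be the pull-back of $N'$ by $f$. Then $N$ is connected and $f$ lifts to a homotopy equivalence $\tilde f\colon N\to N'$. The open sets $U^g=\tilde f^{-1}(V^g)$ are disjoint, and $p$ maps each of them diffeomorphically onto $U_1$. Define $a^g$ to be $p^*a_1$ on $U^g$ and zero elsewhere. It is a piece on $N$, with
\[
v(a^g)=v_1>0\,.
\]

We check condition (B) for $U^g$. Any class in $H^2(N)$ has the form $\tilde f^*c$ with $c\in H^2(N')$. The restriction of $c$ to $V^g$ has a representative with compact support in $V^g$. The map $\tilde f\colon U^g\to V^g$ is a copy of $f\colon U_1\to V_1$, so it is proper. The pull-back of this representative thus has compact support in $U^g$, as required.

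By Proposition \ref{11}, the harmonic part of every $a^g$ has type $(1,1)$. Part (i) of Proposition \ref{index} shows that $G$ is finite, and part (ii) shows that it cannot have two distinct elements. So $G$ is trivial.

\medskip
\noindent\emph{The sign of $v_2$.} The argument just given verifies (B) for $U_1$ and $U_2$ on the trivial covering $N=M$. Hence both $[a_1]$ and $[a_2]$ have type $(1,1)$, and Proposition \ref{index} gives either $v_2<0$ or $c_2=0$. In the second case every $c\in H^2(M_2)$ satisfies
\[
c\cup[\omega]=c\cup c_1=0\quad\mbox{in }H^4(M)\,.
\]
For $n\geq 3$ the hard Lefschetz theorem then forces $c=0$, so $b_2(M_2)=0$.

\medskip
Finally, a summand with $b_2=0$ has volume zero, so it must be $M_2$, and a simply connected homology sphere is a homotopy sphere. \qed

\begin{oss}
The theorem is not a restriction on the group alone. For instance, let $\Sigma$ be a homology $2n$-sphere, $n\geq3$, whose fundamental group is the binary icosahedral group, and let $X$ be any simply connected projective $n$-fold. Then $X\#\Sigma$ has the cohomology ring of a projective manifold. Its fundamental group is finite, hence also that of a projective manifold. Yet $X\#\Sigma$ does not have the homotopy type of a compact K\"ahler manifold.
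\end{oss}

\section{Proof of Theorem \ref{lef} and Corollary \ref{symp}}\label{prooflef}

\begin{proof}[Proof of Theorem \ref{lef}]
Let $U_1,\dots,U_m$ be the finitely many components of $U$ which meet $\supp a$. Let $a_i$ be equal to $a$ on $U_i$ and to zero elsewhere. Since $\omega-a$ is exact, every $a_i$ is a piece on $M$, and
\[
\sum_{i=1}^m v(a_i)=\int_M\omega^n>0\,.
\]
If $n=3$, the map $H^2_c(U_i)\to H^2(U_i)$ is onto for every $i$. So Proposition \ref{11} applies under either hypothesis, and each $[a_i]$ has type $(1,1)$. By Proposition \ref{index}, exactly one volume is positive, say $v(a_1)$.

Let $p\colon N\to M$ be the covering associated with the image of $\pi_1(U_1)$ in $\pi_1(M)$. Some component $\tilde U$ of $p^{-1}(U_1)$ is mapped diffeomorphically onto $U_1$. Let $\tilde a$ be equal to $p^*a_1$ on $\tilde U$ and to zero elsewhere. It is a piece of volume $v(a_1)>0$, and Proposition \ref{11} applies to it as well. By Proposition \ref{index}(i), the covering has finite degree $k$.

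The form $b=p^*a_1-\tilde a$ is then a piece, with support disjoint from that of $\tilde a$. Its class has type $(1,1)$, being the difference of two such classes, and
\[
v(b)=(k-1)\,v(a_1)\,.
\]
Proposition \ref{index}(ii) now gives $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{symp}]
Let $\omega$ be a K\"ahler form with $[\omega]=[\Omega]$. The two forms induce the same orientation, and $\omega$ can be replaced by $\Omega$ when computing volumes.

\smallskip
(i) Let $D$ be dual to $k[\Omega]$, with $k>0$. Take for $U$ the union of disjoint tubular neighbourhoods $U_i$ of the components $D_i$ of $D$, and for $a$ a Thom form of $D$ divided by $k$. For every $i$,
\[
\int_{U_i}a\wedge\Omega^{n-1}=\frac1k\int_{D_i}\Omega^{n-1}>0\,,
\]
so the statement follows from Theorem \ref{lef}.

\smallskip
(ii) Let $\chi$ be a cut-off function which equals $1$ near $\partial W$ and is supported where $\lambda$ is defined. The form $a=\Omega-d(\chi\lambda)$ has compact support in $U=M\setminus\partial W$. Let $V$ be a component of $M\setminus W$. Its boundary is a union of components of $\partial W$, with the opposite orientation. Therefore
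\[
\int_V a\wedge\Omega^{n-1}=\int_V\Omega^n+\int_{\partial W\cap\overline V}\lambda\wedge(d\lambda)^{n-1}>0\,.
\]
By Theorem \ref{lef} there is only one such component, and its fundamental group surjects onto $\pi_1(M)$.

Suppose that $\partial W$ is disconnected and let $Y$ be one of its components. As $W$ and $M\setminus W$ are connected, some loop meets $Y$ transversally in a single point. The Poincar\'e dual of $Y$ is then a non-zero class in $H^1(M)$. Its product with $[\Omega]$ vanishes, because $\Omega$ is exact near $Y$. This contradicts the hard Lefschetz theorem.
\end{proof}

\section{Proof of Theorem \ref{example}}\label{proofex}

We look for two classes that have product zero, add up to a K\"ahler class, and are exchanged by a free involution. We then realize multiples of them by disjoint submanifolds.

Let $E=\C/\Z[\mathrm e^{2\pi\ui/3}]$ and $A=E^4$, with coordinates $z_1,\dots,z_4$. Set $e_j=\ui\,dz_j\wedge d\bar z_j$ and
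\[
\eta=\frac{1}{\sqrt3}\sum_{j=1}^4e_j\,,\qquad \sigma=dz_1\wedge dz_3+dz_2\wedge dz_4\,,\qquad s=\sigma+\bar\sigma\,.
\]
The curve $E$ has area $\sqrt3/2$, so $\eta$ is an integral K\"ahler form. The periods of $\sigma$ lie in $\Z[\mathrm e^{2\pi\ui/3}]$, so $s$ is integral too.

We have $\sigma^2\eta=\bar\sigma^2\eta=0$ for reasons of type. Moreover $\sigma\bar\sigma=e_1e_3+e_2e_4$, up to terms which are annihilated by every $e_j$. Consequently
\begin{equation}\label{cubic}
s^2\eta=2\,\sigma\bar\sigma\eta=\frac{2}{\sqrt3}\sum_{i<j<k}e_ie_je_k=\eta^3\,.
\end{equation}

The holomorphic involution
\[
\iota(z_1,z_2,z_3,z_4)=\left(z_1+\tfrac12,\,z_2,\,-z_3,\,-z_4\right)
\]
has no fixed points, and it satisfies $\iota^*\eta=\eta$ and $\iota^*s=-s$. Thus $\eta$ descends to a K\"ahler form with rational class on $A/\iota$, which is projective. Let $M\subset A/\iota$ be a smooth very ample divisor dual to a multiple of this class. Let $p\colon\hat M\to M$ be the induced double covering, where $\hat M\subset A$.

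By the Lefschetz hyperplane theorem, $\hat M$ is connected and the restriction $H^2(A;\Q)\to H^2(\hat M;\Q)$ is an isomorphism. By \eqref{cubic}, the class $[\eta]^2-[s]^2$ pairs to zero on $\hat M$ with every class in $H^2(A;\Q)$. Poincar\'e duality then gives
\begin{equation}\label{zero}
[\eta+s]\cup[\eta-s]=0\quad\mbox{in }H^4(\hat M;\Q)\,.
\end{equation}

Let $L$ be a smooth complex line bundle on $\hat M$ with first Chern class $[\eta+s]$. For $k\geq 1$ consider the complex vector bundle $F_k=p_*L^k$ of rank two on $M$, whose fibre at $p(q)$ is $L^k_q\oplus L^k_{\iota(q)}$.

\begin{lem}\label{section}
For some $k\geq 1$ the bundle $F_k$ has a nowhere vanishing section.
\end{lem}
\begin{proof}
Since $p^*F_1=L\oplus\iota^*L$, and $p^*$ is injective on rational cohomology, equation \eqref{zero} shows that the Euler class $e(F_1)$ is torsion.

For $m\geq1$ the formula $(u,w)\mapsto(u^m,w^m)$ defines a fibre-preserving map
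\[
\psi_m\colon F_k\setminus 0\to F_{mk}\setminus 0\,.
\]
The fibres are homotopy equivalent to $S^3$, and $\psi_m$ has degree $m^2$ on them. Hence $e(F_m)=m^2e(F_1)$, which vanishes for a suitable $m$. For this $m$ the bundle $F_m$ has a nowhere vanishing section over the $4$-skeleton of a triangulation of $M$.

The obstructions to extending a section over a $5$-cell and over a $6$-cell lie in
\[
\pi_4(S^3)=\Z/2\qquad\mbox{and}\qquad\pi_5(S^3)=\Z/2\,,
\]
respectively. A self-map of $S^3$ of degree $4$ is homotopic to the fourth power map of the group $S^3$, so it acts on every homotopy group as multiplication by $4$. Composition with $\psi_2$ therefore kills the obstruction on each cell. We obtain a nowhere vanishing section of $F_{2m}$ over the $5$-skeleton, and then one of $F_{4m}$ over $M$.
\end{proof}

A nowhere vanishing section of $F_k$ is a section $t$ of $L^k$ such that $t(q)$ and $t(\iota(q))$ are never both zero. This condition is open, so we may take $t$ smooth and transverse to the zero section. The zero set $\hat D$ of $t$ is a closed oriented submanifold of $\hat M$, dual to $k[\eta+s]$ and disjoint from $\iota(\hat D)$.

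It follows that $D=p(\hat D)$ is a closed oriented submanifold of $M$ and that
\[
p^{-1}(D)=\hat D\sqcup\iota(\hat D)\,.
\]
In particular $p$ is trivial over $D$. The submanifold $p^{-1}(D)$ is dual to $k[\eta+s]+k[\eta-s]=2k[\eta]$, so $D$ is dual to the K\"ahler class $2k[\eta]$ on $M$. \qed

\begin{oss}
Since $s\,\eta^3=0$, both $\hat D$ and $\iota(\hat D)$ have positive volume. So on $\hat M$ the uniqueness statement of Theorem \ref{lef} fails as well.
\end{oss}

\section{Further Developments}\label{further}

Two cases lie outside the reach of the method. For $n=2$ there is no cubic form on $2$-forms, so Lemma \ref{half} has no counterpart, and we obtain nothing on Gompf's conjecture. For $n=3$ we do not know whether Corollary \ref{symp} holds. The submanifold of Theorem \ref{example} is produced by obstruction theory, and we do not claim that it can be made symplectic.

It also remains to decide whether a weak form of Theorem \ref{lef} survives on every K\"ahler threefold: must the image of $\pi_1(U_1)$ have finite index for each component $U_1$ of positive volume? By Proposition \ref{index}, in a counterexample the harmonic part $h$ of the lifted piece could not have type $(1,1)$. By Lemma \ref{half}, an infinite covering would then carry a non-zero square-integrable holomorphic $2$-form $h^{2,0}$ satisfying the relation \eqref{eqhalf}.

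\end{document}
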